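\documentclass[a4paper]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\iso}{\cong}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmquote}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{clly}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\title{Profinite rigidity of Coxeter groups and its limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that even Coxeter groups, Coxeter groups of large type and one-ended hyperbolic Coxeter groups are distinguished from all other Coxeter groups by their profinite completions, and that every Coxeter group shares its completion with only finitely many others. We also construct arbitrarily large families of non-isomorphic Coxeter groups, and of residually finite Artin groups, with the same profinite completion. Hence the Coxeter groups with labels in a given set are distinguished by their finite quotients precisely when that set does not contain both 2 and an odd number. Furthermore we determine exactly when two hyperbolic Coxeter groups have the same completion.
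\end{abstract}

Kropholler and Wilkes \cite{KW} showed that right-angled Artin groups (RAAGs) are distinguished from each other by their finite quotients, and likewise right-angled Coxeter groups (RACGs). Corson, Hughes, M\"oller and Varghese \cite[Question 1.1]{CHMV} asked whether the same is true of all Coxeter groups. Here we show that it is not, either for Coxeter groups or for Artin groups (Theorem \ref{examples}), although for Coxeter groups the ambiguity is always finite (Theorem \ref{finite}). We then find exactly which sets of edge labels may replace the single label 2 in the theorem on RACGs (Theorem \ref{labels}), and classify hyperbolic Coxeter groups up to profinite isomorphism (Theorem \ref{hyperbolic}). The positive results rest on a study of torsion in the profinite completion.

We begin by fixing notation.
\begin{defn}
Let $\Gamma$ be a finite simplicial graph with vertex set $S$, whose edges $\{s,t\}$ carry integer labels $m_{st}\geq 2$. The \emph{Artin group} of $\Gamma$ is generated by $S$, with a relation $sts\cdots=tst\cdots$ ($m_{st}$ letters on each side) for each edge. The \emph{Coxeter group} $W$ has the further relations $s^2=1$. We call $W$ \emph{even} if all labels are even, and of \emph{large type} if all labels are at least 3.

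For $J\subseteq S$ put $W_J=\langle J\rangle$, and call $J$ \emph{spherical} if $W_J$ is finite. Let $J^\perp$ be the set of vertices joined to every vertex of $J$ by an edge labelled 2.
\end{defn}
Throughout, $W'$ is a second Coxeter group, with graph $\Gamma'$ and vertex set $S'$. Coxeter groups are residually finite, so when the profinite completions $\wh W$ and $\wh{W'}$ are isomorphic we identify them and regard $W,W'$ as dense subgroups of one profinite group $G$. A bar denotes closure.
\begin{defn}
The \emph{genus} of $W$ is the set of isomorphism classes of Coxeter groups $W'$ with $\wh{W'}\iso\wh W$. We call $W$ \emph{rigid} if its genus has one element.
\end{defn}
RACGs are rigid \cite{CHMV}, and Liu \cite{Liu} has proved the analogue for RAAGs among Artin groups. The strongest earlier results known to us include the following.
\begin{thmquote}[Hughes, M\"oller, Varghese \cite{HMV}]
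A Coxeter group is rigid if all its labels are divisible by 4, if $\Gamma$ is a forest with odd labels, if it is virtually abelian, or if it is the reflection group of a regular hyperbolic polygon or a compact hyperbolic simplex. Its genus is finite if all labels are odd, if all labels are at least 4, or if it is hyperbolic and all cliques of $\Gamma$ are spherical.
\end{thmquote}
The abstract isomorphism problem for Coxeter groups is the subject of recent work of Fioravanti \cite{Fio}, which we will not need.

We use the basic theory in \cite{Davis} freely. Conjugates of the $W_J$ are \emph{parabolic}, and every subgroup lies in a smallest parabolic subgroup, its \emph{parabolic closure}. For an edge $e$, any non-trivial rotation in the dihedral group $W_e$ has parabolic closure $W_e$. The maximal finite subgroups are the conjugates of the $W_J$ with $J$ maximal spherical. The Tits representation, with basis $(\alpha_s)_{s\in S}$ and invariant form $(\cdot,\cdot)$, is defined over a ring of algebraic integers, and its reductions modulo primes extend to $\wh W$. Reducing modulo an odd prime shows that $s\notin\ol{W_{S\smallsetminus s}}$. By \cite{Deo}, every involution is a product of distinct commuting reflections, and:
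\begin{itemize}
\item[(D)] Suppose that for each $s\notin J\cup J^\perp$ the irreducible component of $J\cup\{s\}$ containing $s$ is not spherical. Then $N_W(W_J)=W_J\times W_{J^\perp}$, and $W_J$ is conjugate into $W_K$ only if $J\subseteq K$.
\end{itemize}

Our control of torsion comes from Serre's \emph{goodness}: the property that $W\to\wh W$ induces isomorphisms on cohomology with coefficients in any finite module. The next proposition is stated by Genevois \cite{Gen}, and goodness is deduced from his work in \cite{HMV}. The usual argument, canonical completion \cite{HW08}, needs a cocompact cubulation, and the standard cubulation is not cocompact in the presence of irreducible affine parabolic subgroups of rank at least three. Since all our positive results depend on this point, we give a proof which covers that case.

\begin{prop}\label{good}
Every Coxeter group has a finite index subgroup which is a retract of a finite index subgroup of a RACG. In particular Coxeter groups are good.
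\end{prop}
We will use the following consequence of \cite[Lemma 2.8]{CM}.
\begin{thmquote}[Grid lemma; Caprace, Marquis \cite{CM}]
There is $N=N(W,S)$ with the following property. Take two chains of more than $2N+1$ nested walls, such that each wall of one crosses each wall of the other. Then either all their reflections lie in an irreducible affine parabolic subgroup or, after discarding $N$ walls from both ends of each chain, the reflections of one chain commute with those of the other.
\end{thmquote}
\begin{proof}[Proof of Proposition \ref{good}]
Let $X$ be the Niblo--Reeves complex \cite{NR}, a locally finite, finite dimensional CAT(0) cube complex on which $W$ acts properly. It contains the Cayley graph of $W$, whose vertices and paths we call chambers and galleries. Its hyperplanes, or walls, are identified with the reflections of $W$.

As in \cite{HW10}, choose a torsion-free normal subgroup $W_0$ of finite index with these properties: no element swaps the sides of a wall; and two distinct walls adjacent to a common vertex lie in different $W_0$-orbits, and cross if they have $W_0$-translates which cross. Indeed, by the separating wall theorem \cite{Cap06} there are finitely many $W$-orbits of such pairs of walls $r,r'$, and the trace of $rr'$ in the Tits representation decides whether they cross. So a congruence subgroup of large prime level will do.

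Label each edge of $X$ by the $W_0$-orbit of its wall. Let $C$ be the RACG on the set of labels, in which two labels commute if they have representatives which cross. For a vertex $x$ and a label $\omega$, let $x\omega$ be the other end of the edge at $x$ labelled $\omega$, or $x$ if there is no such edge. This defines a right action of $C$ on the vertices which commutes with $W_0$. We will modify it so as to have finitely many $W_0$-orbits.

Let $A=gW_Jg^{-1}$ range over the irreducible affine parabolic subgroups of rank at least three. By (D) the coset $gW_{J\cup J^\perp}$ depends only on $A$. Its convex hull $Y_A\subseteq X$ is crossed by exactly the walls of $N_W(A)$, and splits as a product with one factor $X_A$ dual to the walls of $A$. The vertex set of $X_A$ is a copy of $\Z^k$, with one coordinate for each parallel class of walls. Every vertex $x$ of $X$ has a projection $x_A\in X_A$. The projections of chambers form one $A$-orbit; let $d_A(x)$ be the distance from $x_A$ to this orbit.

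\smallskip\noindent\emph{Claim 1. There is $R$ such that (a) if $d_A(x)>R$ then $x$ and its neighbours lie in $Y_A$; and (b) if $x\in Y_A$, and $A'\neq A$ does not commute with $A$, then $d_{A'}(x)\leq R$.}

Take $A=W_J$, with positive null vector $\delta$. If the conclusion of (a) fails then $x$ is adjacent to a wall $r\notin N_W(A)$, with root $\beta$. Comparing $x$ with a chamber adjacent to $r$, we see that $d_A(x)$ is at most the number of walls of $A$ crossing $r$. The functional $-(\cdot,\delta)$ lies in the closed fundamental chamber of the Tits cone, with stabiliser $W_{J\cup J^\perp}$, so $(\beta,\delta)\neq0$. Hence $(\beta,\cdot)$ is injective on each of the finitely many families of roots of $A$ which are congruent modulo $\R\delta$. The form takes only finitely many values on pairs of crossing walls, and (a) follows. In (b), $A'\cap N_W(A)$ is a proper parabolic subgroup of $A'$, hence finite, so boundedly many walls of $A'$ cross $Y_A$.

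\smallskip\noindent\emph{Claim 2. For each $R'$, the vertices $x$ with $d_A(x)\leq R'$ for all $A$ lie at bounded distance from the set of chambers.}

Otherwise there are such vertices $x_n\to\infty$, each having $1$ as a nearest chamber. Writing $I(x)$ for the set of walls separating $x$ from 1, this means that
\begin{equation}\label{half}
|I(x_n)\cap I(w)|\leq \tfrac12|I(w)|\quad\text{for all }w\in W.
\end{equation}
After passing to a subsequence the $I(x_n)$ converge pointwise to an infinite set $I$. By Ramsey's theorem $I$ contains an infinite nested chain $r_1,r_2,\ldots$. Take a shortest gallery from 1 to a chamber adjacent to $r_k$; we may assume that these converge to an infinite minimal gallery. By \eqref{half} it crosses infinitely many walls outside $I$, and hence a nested chain $q_1,q_2,\ldots$ of them.

Fix $i$ and let $k$ be large. Then $q_i$ crosses $r_k$, since otherwise it would separate $r_k$ from 1 and so lie in $I$. It does not commute with $r_k$, since otherwise reflection in $q_i$ would shorten the gallery to $r_k$. By the grid lemma, the parabolic closure $A=gW_Jg^{-1}$ of $\langle q_1,q_2\rangle$ is irreducible affine of rank at least three and contains almost all $r_k$. Thus $(x_n)_A\to\infty$. Choose $w_n\in gW_J$ with $(w_n)_A$ within $R'$ of $(x_n)_A$. Then $|I(w_n)|\to\infty$, while all but $|I(g)|+R'$ walls of $I(w_n)$ lie in $I(x_n)$. This contradicts \eqref{half} and proves the claim.

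\smallskip
Let $T_A\leq\Z^k$ be the translation subgroup of $A$, and let $\Lambda_A$ consist of the vectors of $M\Z^k$ orthogonal to $T_A$. The labels in each parallel class are periodic, so for suitably divisible $M$ the group $\Lambda_A$ acts on $Y_A$ preserving labels. It acts freely, with finitely many orbits, on the vertices of $X_A$ modulo translations parallel to $\R T_A$. So for large $M$ it has a set of orbit representatives $\Omega_A\subseteq X_A$ which is invariant under those translations, contains all vertices with $d_A\leq R+4$, and has $d_A$ bounded. By the choice of $W_0$, the group $W_0\cap N_W(A)$ acts on $X_A$ through $T_A$. So we may choose the $\Omega_A$ to be $W_0$-equivariant. Put
\[Z=\{x : x_A\in\Omega_A\text{ for all }A\}.\]
This set contains all chambers, and by Claim 2 it consists of finitely many free $W_0$-orbits.

For any vertex $x$, Claim 1 shows that the groups $A$ with $x_A\notin\Omega_A$ commute with each other and satisfy $x\in Y_A$. Translating each of these coordinates into $\Omega_A$ by an element of $\Lambda_A$ gives a vertex $\kappa(x)$, which lies in $Z$ by Claim 1(b). For $z\in Z$ define $z\ast\omega=\kappa(z\omega)$. We claim that
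\[(z\ast\omega)\ast\omega'=\kappa(z\omega\omega').\]
Let $\mathcal D=\{A: d_A(z)>R+2\}$ and $\Lambda=\prod_{A\in\mathcal D}\Lambda_A$, which acts on $\bigcap_{A\in\mathcal D}Y_A$. Let $\lambda\in\Lambda$, and let $x$ be within distance two of $z$. For $A\in\mathcal D$ the coordinate $(\lambda z)_A$ either equals $z_A$ or lies outside $\Omega_A$, so $d_A(\lambda x)>R$. By Claim 1(a), $\lambda$ therefore matches all edges at $x$ with all edges at $\lambda x$, and $(\lambda x)\omega'=\lambda(x\omega')$. For $A\notin\mathcal D$ we have $d_A(\lambda x)\leq R+4$ by Claim 1(b). Hence $\kappa(\lambda x)=\kappa(x)$ is the unique point of $\Lambda x\cap Z$. The displayed formula follows.

Thus $\ast$ is an action of $C$ on $Z$ commuting with $W_0$. The stabiliser $C_0$ of the orbit $W_0\cdot1$ has finite index in $C$, and $c\mapsto 1\ast c$ is a homomorphism $C_0\to W_0$. Reading the labels along a gallery from 1 to $w$ gives a homomorphism $W_0\to C_0$ which splits it; this is well defined because the walls through a $2m_{st}$-gon pairwise cross. Finally RACGs are good, and goodness passes to retracts and to commensurable groups \cite[Section 3]{MZ}.
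\end{proof}

Boggi and Zalesskii \cite[Theorem A]{BZ} proved that a residually finite good group, virtually of finite type, has the same conjugacy classes of finite $p$-subgroups as its completion, and that their normalisers and centralisers are dense in the profinite ones. We therefore have the following, which we use constantly.
\begin{clly}\label{psub}
Every finite $p$-subgroup of $\wh W$ is conjugate into $W$. If $Q\leq W$ is a finite $p$-subgroup then $N_{\wh W}(Q)=\ol{N_W(Q)}$, and any $g\in\wh W$ with $g^{-1}Qg\leq W$ lies in $\ol{C_W(Q)}\,W$.
\end{clly}

This already bounds the genus.
\begin{theorem}\label{finite}
Every Coxeter group has finite genus.
\end{theorem}
\begin{proof}
Let $\wh W=\wh{W'}=G$ and $n=|S|$. Each prime power dividing a label of $\Gamma'$ is the order of an element of $W$, so these labels are bounded. It remains to bound $|S'|$.

Each $s\in S$ is conjugate to a product of $k$ distinct commuting reflections of $W'$. These generate $(\Z/2)^k$, which is conjugate into $W\leq{\rm GL}_n(\R)$, so $k\leq n$. Hence $G$ is topologically generated by at most $n^2$ conjugates $r_i$ of elements of $S'$. Let $V$ be the Tits representation of $W'$ over a finite field of odd characteristic. Each $(r_i-1)V$ is a line, and $G$ acts trivially on the quotient of $V$ by the sum of these lines. This sum therefore contains $(s-1)\alpha_s=-2\alpha_s$ for all $s\in S'$. So $|S'|\leq n^2$.
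\end{proof}

To obtain rigidity we need finite subgroups other than $p$-groups. Call an edge \emph{large} if its label is at least 3. If $W$ is even then killing the generators outside $K\subseteq S$ gives a retraction $\pi_K\colon\wh W\to\ol{W_K}=\wh{W_K}$, with $\pi_K(W_L)=W_{K\cap L}$. Moreover a spherical $W_J$ is then the direct product of the $W_e$, for large edges $e\subseteq J$, and groups of order two.

\begin{lem}\label{super}
Let $W$ be even or of large type. Then a finite Coxeter group contained in $\wh W$ has no irreducible factor of rank at least three, and is conjugate into $W$.
\end{lem}
\begin{proof}
An irreducible finite Coxeter group of rank at least three contains ${\rm Alt}(4)$. So it suffices to show that $\wh W$ does not contain ${\rm Alt}(4)$, and that each finite supersoluble $F\leq\wh W$ is conjugate into $W$. We may assume that $F$ is not a 2-group. Then it has a non-trivial normal $p$-subgroup $Q$ with $p$ odd, which we may take to lie in $W$.

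If $W$ has large type, then $Q$ and any Klein four-group in $W$ have conjugates of edge groups as parabolic closures. By (D) and Corollary \ref{psub} their normalisers in $\wh W$ lie in these dihedral groups. This gives both statements.

Let $W$ be even. Given a copy of ${\rm Alt}(4)$, conjugate its four-group into a spherical $W_J$. Then $\pi_J$ embeds ${\rm Alt}(4)$ in the supersoluble group $W_J$, which is absurd. Next, we may assume that $Q$ has parabolic closure $W_J$, where $J$ is a union of large edges. By (D) we have $F\leq W_J\times\wh{W_{J^\perp}}$. Now apply induction on $|S|$ to the image of $F$ in the second factor.
\end{proof}

We recall two more tools. If $W=W_I\ast_{W_{I\cap J}}W_J$, then $\wh W$ is the profinite amalgam of the closures of these subgroups. It acts on a profinite tree whose stabilisers are their conjugates \cite{Ribes}. Finite groups fix vertices, and non-empty fixed sets and intersections of subtrees are subtrees. Consequently finitely many pairwise intersecting subtrees have a common vertex; we call this the \emph{Helly property}.

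Secondly, let $\{x,y\}$ be an edge with odd label, and take any union of components of the complement of $\{x,y\}\cup\{x,y\}^\perp$. Conjugating its vertices by the longest element of $\langle x,y\rangle$ gives a new Coxeter generating set, in which the edges from those components to $x$ and to $y$ are exchanged. This is a \emph{twist} \cite{BMMN}.

\begin{theorem}\label{even}
Even Coxeter groups are rigid.
\end{theorem}
As in \cite{CHMV} we compare maximal finite subgroups using retractions. The treatment of odd edges parallels Mihalik's work in the abstract setting \cite{Mih}.
\begin{proof}
Let $W$ be even and $\wh W=\wh{W'}=G$. Since $G$ is Hopfian, it suffices to construct an epimorphism $W'\to W$. Among Coxeter generating sets of $W'$ of a given size, choose $S'$ to maximise the sum of the squares of the vertex degrees of $\Gamma'$. The letters $J,L$ will denote maximal spherical subsets of $S$.

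The longest element $w_J$ is a central involution of $W_J$ with parabolic closure $W_J$, so $C_G(w_J)=W_J$ by (D). Conjugating $w_J$ into $W'$ and applying Corollary \ref{psub} there, we find that $W_J$ is conjugate into $W'$, say into a maximal finite subgroup $W'_{J'}$. This in turn is conjugate into some $W_L$ by Lemma \ref{super}, and applying $\pi_J$ gives $L=J$. So $W_J$ is conjugate to $W'_{J'}$. By Lemma \ref{super} again, every finite subgroup of $W'$ is conjugate in $G$ into some $W'_{J'}$, and (D) applies to every large edge of $\Gamma'$.

\smallskip\noindent\emph{Claim 1. Each odd edge $\{x,y\}$ of $\Gamma'$ has an end all of whose neighbours lie in $\{x,y\}\cup\{x,y\}^\perp$.}

Let $Q\leq\langle xy\rangle$ have prime order. It is conjugate in $G$, and hence in $W'$, into some $W'_{J'}$. So $x,y\in J'$ by (D). For the proof of this claim we may conjugate so that $W'_{J'}=W_J$. Choose a large edge $e=\{a,b\}\subseteq J$ with $\pi_e(Q)\neq1$. As $Q$ is normal in $W_J$, both $a$ and $b$ invert it, and so $Q\leq W_e$. The element $\pi_e(x)$ is a reflection, say conjugate to $a$.

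Since $b$ inverts $Q$, its component in the direct factor $\langle x,y\rangle$ of $W'_{J'}$ is a reflection. So its parabolic closure in $W'$ contains a conjugate of $x$. If $b\in L$ then $b$ is conjugate in $W'$ into $W'_{L'}$; hence so is $x$, and applying $\pi_{\{a\}}$ gives $a\in L$. Thus every neighbour of $b$ lies in $\{a\}\cup e^\perp$, and
\[W=W_{S\smallsetminus b}\ast_{W_{\{a\}\cup e^\perp}}W_{e\cup e^\perp}.\]
In the associated profinite tree let $v$ be the vertex with stabiliser $\ol{W_{e\cup e^\perp}}$, a group which normalises $Q$. Applying $\pi_e$ shows that $Q$ fixes no edge, so $v$ is its only fixed point. Let $x,s_1,\ldots,s_r,y$ be a simple path in $\Gamma'$ with $r\geq1$. The subtrees ${\rm Fix}(x)$, ${\rm Fix}(y)$ and $\bigcup{\rm Fix}(s_i)$ meet pairwise, so some $s_i$ fixes $v$. This $s_i$ normalises $Q$, and so lies in $\{x,y\}^\perp$ by (D).

Hence no component of the complement of $\{x,y\}\cup\{x,y\}^\perp$ is adjacent to both $x$ and $y$. Suppose that $x$ and $y$ have $k$ and $l$ neighbours in this complement. Twisting the components adjacent to $y$ increases the sum of the squared degrees by $2kl$. So $kl=0$, proving the claim.

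\smallskip
Choose one such end of each odd edge; call it a \emph{leaf}, and call the other end its \emph{partner}. A leaf lies on only one large edge, so partners are not leaves. Say that $K\subseteq S'$ is \emph{closed} if it contains the partner of each of its leaves. Maximal spherical sets and their intersections are closed. For closed $K$ there is a retraction $W'\to W'_K$ sending each leaf outside $K$ whose partner is in $K$ to that partner, and all other generators outside $K$ to 1. It carries $W'_{K_1}$ onto $W'_{K\cap K_1}$ for closed $K_1$.

Extending these retractions to $G$, we see that a subgroup conjugate in $G$ into both $W'_K$ and $W'_{K_1}$, for closed spherical $K,K_1$, is conjugate into $W'_{K\cap K_1}$. So every maximal spherical subset of $S'$ is one of the sets $J'$. Also each $a\in S$ is conjugate into $W'_{K(a)}$, where $K(a)=\bigcap_{J\ni a}J'$.

\smallskip\noindent\emph{Claim 2. For each large edge $e=\{a,b\}$ of $\Gamma$ there is an automorphism $\sigma_e$ of $W_e$, trivial on the abelianisation, with $\sigma_e\pi_e(W'_{J'})=W_{J\cap e}$ for all $J$.}

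The group $\pi_e(W'_{J'})$ is conjugate to $W_{J\cap e}$, so only the cases $J\cap e=\{a\}$ and $J\cap e=\{b\}$ matter. Choose $s_a\in K(a)$ with $\pi_e(s_a)$ not central in $W_e$. Whenever $J\cap e=\{a\}$, the group $\pi_e(W'_{J'})$ is generated by $\pi_e(s_a)$, which is then conjugate to $a$. Define $s_b$ similarly. If at most one of the two cases occurs, an inner automorphism will do.

Suppose both occur, and take $L\supseteq e$, so that $s_a,s_b\in L'$. Some dihedral factor of $W'_{L'}$ has non-abelian image in $W_e$, and all other factors then have central image. So the generators of this factor are $s_a,s_b$, and their images generate $W_e$ modulo its centre. Being non-conjugate reflections they also generate the abelianisation, and so they generate $W_e$. Let $\sigma_e$ send them to $a,b$. This proves the claim.

\smallskip
Define an isomorphism $f_J\colon W'_{J'}\to W_J$ by applying $\pi_J$, and then $\sigma_e$ on each factor $W_e$. For $s\in J'$, the projections of $f_J(s)$ to the vertices $a$ and large edges $e$ of $J$ are $\pi_{\{a\}}(s)$ and $\sigma_e\pi_e(s)$. If also $s\in L'$, then $\pi_{\{a\}}(s)=1$ for $a\notin L$, and $\sigma_e\pi_e(s)\in W_{L\cap e}$. Hence $f_J(s)\in W_{J\cap L}$. The same holds for $f_L(s)$, and the two have the same projections, so they are equal. Every edge of $\Gamma'$ lies in some $J'$, so the $f_J$ combine to give an epimorphism $W'\to W$.
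\end{proof}
\begin{rmk}
Pro-$p$ completions, which suffice in \cite{KW}, cannot suffice here: they do not distinguish an edge labelled 2 from an edge labelled 6.
\end{rmk}

We next show that rigidity fails as soon as an odd label is allowed alongside the label 2. Varying the amalgamating map is a known source of non-isomorphic virtually free groups with the same completion; see Grunewald and Zalesskii \cite{GZ}. Our task is to do this within Coxeter and Artin groups.

\begin{theorem}\label{examples}
For every odd $m\geq3$ and every $n$, there are $n$ pairwise non-isomorphic Coxeter groups with labels in $\{2,m\}$ and isomorphic profinite completions. For $m=3$ they may be taken virtually free. There are also $n$ pairwise non-isomorphic residually finite Artin groups with labels in $\{2,3\}$ and isomorphic profinite completions.
\end{theorem}
\begin{proof}
For $k\geq2$ we define a complete labelled graph $\Theta_k$ with $k$ commuting \emph{marked} vertices. If $m=3$ take type $A_{2k-1}$ with alternate generators marked. Its Coxeter and Artin groups are ${\rm Sym}(2k)$ and the braid group on $2k$ strands. If $m>3$, where we consider only the Coxeter group, let the edges labelled $m$ form a tree with a centre and $k+1$ legs of length two. Label all other pairs by 2, and mark the tips of $k$ legs.

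Every permutation of the marked generators is induced by an inner automorphism. For $m=3$ one permutes pairs of points or strands. For $m>3$, conjugation by the longest element of an edge labelled $m$ swaps its ends. So we can slide any marked generator along the tree to the vacant tip while fixing the others, and such moves produce every permutation.

Let $M$ be a $2\times2$ matrix of non-negative integers, with at most one zero entry and with row and column sums at least two. Let $K=\bigsqcup K_{ij}$ with $|K_{ij}|=M_{ij}$. For each row $i$ take a graph $\Theta_k$ with marked set $K_{i1}\cup K_{i2}$, and join these two graphs by edges labelled 2. Do the same for the columns, and glue the two joins along $K$. The Coxeter or Artin group of the result is
\[H_M=A\ast_CB,\qquad A=A_1\times A_2,\quad B=B_1\times B_2,\]
where $C=(\Z/2)^K$ or $\Z^K$.

We first show that $\wh{H_M}$ depends only on the row and column sums. For a finite group $F$ and $\rho\colon C\to F$, let $n_A(\rho)$ and $n_B(\rho)$ count the extensions of $\rho$ to $A$ and to $B$. These numbers depend only on the $F$-conjugacy class of $\rho$, and
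\[|{\rm Hom}(H_M,F)|=\sum_\rho n_A(\rho)\,n_B(\rho).\]
The permutations $\tau$ of $K$ for which $\rho\tau$ is conjugate to $\rho$ form a group. If $n_A(\rho)n_B(\rho)\neq0$, this group contains all permutations of each row and of each column, and so it is ${\rm Sym}(K)$. Call such $\rho$ symmetric; only symmetric $\rho$ contribute to the sum. Changing $M$ without changing its row and column sums replaces $n_B(\rho)$ by $n_B(\rho\tau)$ for a fixed $\tau$, and for symmetric $\rho$ this has no effect. So the number of homomorphisms to each $F$ is unchanged. By induction on $|F|$ so is the number of epimorphisms, and hence so is the profinite completion \cite{DFPR}.

Next, $H_M$ is residually finite and $C$ is separable in it. This is clear for Coxeter groups. In the Artin case, the squares of the marked generators are part of a basis for the abelianisation of the pure subgroup $A_0\leq A$. So $C^2$ is a retract of $A_0$, whence $C$ is separable in $A$; and $[A_0,A_0]A_0^N$ meets $C$ in $C^{2N}$. The same holds for $B$. Hence any two finite index normal subgroups of $A$ and $B$ contain others which both meet $C$ in $C^{2N}$, for all suitably divisible $N$. Thus $H_M$ maps onto amalgams of finite groups in which a given reduced word remains reduced, or a given non-trivial element of $C$ survives. Such amalgams are residually finite, as required.

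Now let $\theta\colon H_M\to H_{M'}$ be an isomorphism. The groups $\theta(A)$ and $\theta(B)$ fix vertices $u,v$ of the Bass--Serre tree of $H_{M'}$. In the Coxeter case this holds because their graphs are complete. In the Artin case, if an element of one direct factor had an axis then the other factor would preserve it, and would be soluble because edge stabilisers are abelian. So both factors have fixed points, and hence so does their product. The same applies to $\theta^{-1}$. Each vertex stabiliser is non-abelian and so fixes just one vertex. It follows that $\theta$ matches up vertex stabilisers.

The stabiliser of an edge of $[u,v]$ contains $\theta(C)$, and its preimage fixes two vertices and so lies in a conjugate of $C$. A separable subgroup is not properly contained in a conjugate of itself, so all edges of $[u,v]$ have stabiliser $\theta(C)$. The translates of $[u,v]$ along a reduced word in $\theta(A)\ast_{\theta(C)}\theta(B)$ therefore concatenate without backtracking, and no element carries one edge of $[u,v]$ to another. There is only one orbit of edges, so $[u,v]$ is an edge. After a conjugation, $\theta$ thus carries $\{A,B\}$ to the pair of factors of $H_{M'}$.

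If one of the groups $A_i,B_j$ is generated by two commuting subgroups, then one of the two is central. This is elementary for symmetric groups; see Paris \cite{Par04,Par07} for braid groups and infinite irreducible Coxeter groups. Projecting to the direct factors, we deduce that $\theta$ respects the unordered pairs $\{[A_i,A_i]\}$ and $\{[B_j,B_j]\}$. Now $[A_i,A_i]\cap[B_j,B_j]$ is the kernel of the exponent sum on $\langle K_{ij}\rangle$, which has rank $\max(M_{ij}-1,0)$. The multiset of these four numbers is therefore an invariant of $H_M$. The matrices
\[\begin{pmatrix}j&2n-j\\2n-j&j\end{pmatrix},\qquad 1\leq j\leq n,\]
give the required groups.
\end{proof}
\begin{rmk}
The matrices $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&2\\2&0\end{smallmatrix}\right)$ give a pair of examples on eleven generators. Both Coxeter groups are amalgams of two copies of ${\rm Sym}(6)\times{\rm Sym}(4)$ over $(\Z/2)^5$.
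\end{rmk}

These Coxeter groups split over finite subgroups. We now show that for hyperbolic groups such splittings are the only source of ambiguity, and that for groups of large type there is no ambiguity at all.
\begin{defn}
A non-empty set $T\subseteq S$ is \emph{inseparable} if $T\smallsetminus K$ spans a connected or empty graph for every spherical $K\subseteq T$. An \emph{atom} is a maximal inseparable set. A \emph{flat triangle} is a triangle with all labels 3.
\end{defn}
If $T$ is inseparable then $W_T$ is finite or one-ended. The groups $W_T$ of the atoms are the vertex groups of a tree of groups decomposition of $W$, whose edge groups are finite and are proper in the adjacent vertex groups \cite{MT}, \cite[Chapter 8]{Davis}. Hence every finite or one-ended subgroup is conjugate into the group of an atom. If $w^{-1}W_Tw\leq W_U$ for atoms $T,U$ and $w\in W$, then $T=U$ and $w\in W_T$.

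From now until the end of Proposition \ref{discrete}, let $W$ be hyperbolic or of large type. Finite dihedral subgroups of $\wh W$ are conjugate into $W$, by \cite[Corollary D]{BZ} or Lemma \ref{super} respectively. Let $\mathcal P$ be the set of conjugates of the groups of flat triangles, which is empty in the hyperbolic case. Then $W$ is hyperbolic relative to $\mathcal P$ \cite{Cap09}, and \emph{quasiconvex} will mean relatively quasiconvex. Quasiconvex subgroups are finitely generated, and the class is closed under intersections and finite index subgroups. It contains the centralisers of finite subgroups, as these are undistorted in a CAT(0) group \cite{Hru}.

Quasiconvex subgroups of $W$ are separable. In the hyperbolic case see \cite{HW10}. For large type $W$ is virtually sparse special, by \cite{HW10,HrW} or by the two claims in Proposition \ref{good}, so \cite[Theorem 15.13]{Wise} applies. We may therefore use:
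\begin{thmquote}[Minasyan \cite{Min}; Minasyan, Mineh \cite{MM}]
Let a finitely generated group be hyperbolic relative to virtually abelian subgroups, with all quasiconvex subgroups separable. Then every finite product of cosets of quasiconvex subgroups is separable.
\end{thmquote}
In particular $\ol{Y_1}\cap\ol{Y_2}=\ol{Y_1\cap Y_2}$ for such cosets. For if $g$ lies in both closures and $N$ is open and normal, then $(Y_1\cap gN)^{-1}(Y_2\cap gN)$ has 1 in its closure, and so contains 1. Combined with Corollary \ref{psub}, applied to generators of prime power order, this gives:
\begin{itemize}
\item[(C)] If $H\leq W$ is generated by finitely many torsion elements, and $g\in\wh W$ conjugates $H$ into $W$, then some element of $W$ induces the same map on $H$.
\end{itemize}

The key step is to approximate a polygon of involutions in $\wh W$ by polygons in $W$, much as Herwig and Lascar \cite{HL} pass between profinite and discrete solutions of equations in free groups. Say that an involution $v\in\wh W$ \emph{meets} a subgroup $A\leq W$ if $a^{-1}va\in W$ for some $a\in\ol A$. For finite $A$ this just means that $v\in W$.

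\begin{lem}\label{polygon}
Let $v_1,\ldots,v_r\in\wh W\smallsetminus W$ be involutions, with each $v_iv_{i+1}$ of finite order. Let $A,B\leq W$ be quasiconvex, and suppose that $v_1$ meets $A$ and $v_r$ meets $B$.
\begin{enumerate}
\item If $W$ is hyperbolic then some $v_j$ meets $A\cap B$.
\item If $W$ has large type and $A\cap B$ is finite, then there is $P\in\mathcal P$ with $A\cap P$ and $B\cap P$ infinite, such that some $v_j$ meets $P$ and lies in $\ol P$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $g_0,\ldots,g_r\in\wh W$, with $g_0\in\ol A$ and $g_r\in\ol B$, such that $a_i=g_{i-1}^{-1}v_ig_{i-1}$ and $g_i^{-1}v_ig_i$ both lie in $W$. By Corollary \ref{psub}, $k_i=g_{i-1}^{-1}g_i$ lies in $\ol{C_W(a_i)}w_i$ for some $w_i\in W$. For $N$ open and normal in $\wh W$, the product
\[(A\cap g_0N)\cdot\prod_{i=1}^r\big(C_W(a_i)w_i\cap k_iN\big)\cdot(B\cap g_r^{-1}N)\]
has 1 in its closure, and so contains 1. Hence there are $h_i\in W\cap g_iN$ with $h_0\in A$, $h_r\in B$ and $h_i\in h_{i-1}C_W(a_i)w_i$. Let $N$ run through a decreasing sequence with trivial intersection, so that $y_i=h_{i-1}a_ih_{i-1}^{-1}$ converges to $v_i$. We pass to subsequences freely. Distances refer to the word metric of $S$, and \emph{near} means at a distance which is bounded along the sequence.

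In the relative Cayley graph take geodesics $\alpha=[1,h_0]$, $\gamma_i=[h_{i-1},h_i]$ and $\beta=[h_r,1]$. Their vertices are near $A$, $C_W(y_i)h_{i-1}=h_{i-1}C_W(a_i)$ and $B$ respectively. So if $c$ is near a vertex of $\gamma_j$ then $c^{-1}y_jc$ is bounded, and we may take it to be constant. Letting $c$ converge in $\wh W$, we find:
\begin{itemize}
\item[$(\ast)$] if some vertex of $\gamma_j$ is near a fixed subgroup $H$, then $v_j$ meets $H$.
\end{itemize}
There is $R$ such that every vertex of a side of our polygon is within $R$ of a vertex of another side \cite[Theorem 3.26]{Osin06}. Let $p$ be the last vertex of $\alpha$ within $R$ of a vertex of $\beta$. Let $p'$ be the next vertex, or $p'=p$ if $p=h_0$. Then $p'$ is near some $\gamma_j$. A point near two subgroups is near their intersection, so $p$ is near $A\cap B$. If $W$ is hyperbolic then $p'$ is near $p$, and $(\ast)$ gives the first statement.

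In the second case, any point near both $\alpha$ and $\beta$ is bounded, so we may take $p$ constant. By $(\ast)$ no vertex of any $\gamma_j$ is bounded, so $p'\to\infty$. Hence $f_0=[p,p']$ is a peripheral edge in a coset $Y=Pp$, which we may take constant, and $A\cap P$ is infinite. Each side has at most one peripheral edge belonging to $Y$. In cyclic order these are $f_0$, then edges $f_1,\ldots,f_l$ on the $\gamma_i$, and possibly an edge of $\beta$. By the bound on isolated components \cite[Proposition 3.2]{Osin07}, the end of each is near the start of the next.

If the edge on $\beta$ were absent or of bounded length, the end of $f_l$ would be near $p$, which we have excluded. So $B\cap P$ is infinite. If $f_1,\ldots,f_l$ all had bounded length then $p'$ would be near $\beta$, which is also excluded. So some $\gamma_j$ has two vertices in $Y$ whose distance tends to infinity, and $v_j$ meets $P$ by $(\ast)$. The element $y_j$ moves both vertices a bounded distance. Distinct peripheral cosets have bounded coarse intersection, so eventually $y_jY=Y$. Thus $y_j\in P$ and $v_j\in\ol P$.
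\end{proof}

\begin{prop}\label{discrete}
Let $W$ be hyperbolic or of large type, let $\wh W=\wh{W'}=G$, and let $T\subseteq S'$ be inseparable. Then either $W'_T$ is conjugate into $W$, or $T$ is a flat triangle and $W'_T$ is conjugate into $\ol P$ for some $P\in\mathcal P$.
\end{prop}
\begin{proof}
Let $M\subseteq T$ be maximal among subsets conjugate into $W$, and conjugate so that $M=T\cap W$. Suppose that $M\neq T$. Let $U$ be a component of $T\smallsetminus M$, and let $\partial\subseteq M$ be the non-empty set of vertices adjacent to $U$. If $s\in\partial$ is adjacent to $v\in U$ then $\langle s,v\rangle$ is conjugate into $W$, so $v$ meets $C_W(s)$ by Corollary \ref{psub}. If $\partial$ is spherical, then inseparability gives $M=\partial$ and $T=\partial\cup U$.

Note that a set of involutions of $W$ with infinite centraliser either generates a finite group or lies in a member of $\mathcal P$. Indeed it lies in the centraliser of an element of infinite order, which is either contained in a member of $\mathcal P$ or finite-by-cyclic.

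Let $W$ be hyperbolic. Applying Lemma \ref{polygon} repeatedly to paths in $U$, we find $v\in U$ which meets $C_W(\partial)$. This centraliser is therefore infinite, so $\partial$ is spherical and equals $M$. But $\partial\cup\{v\}$ is conjugate into $W$, contradicting maximality.

Let $W$ have large type. We first check that for $P\in\mathcal P$ the set $S'\cap\ol P$ has at most three elements, pairwise joined by edges labelled 3. Suppose that $s,t$ in this set are not adjacent. Then $G$ acts on the profinite tree of the splitting of $W'$ with factors $W'_{S'\smallsetminus s}$ and $W'_{S'\smallsetminus t}$. By the Helly property $\ol P$ fixes a vertex. So ${\rm Fix}(s)$, ${\rm Fix}(t)$ and the base edge meet pairwise, and $s,t$ fix a common end of that edge. This contradicts $s\notin\ol{W'_{S'\smallsetminus s}}$ or $t\notin\ol{W'_{S'\smallsetminus t}}$. Thus $S'\cap\ol P$ is a clique. Since $\ol P=\wh\Z{}^2\rtimes{\rm Sym}(3)$, its labels are all 3 and its group is virtually abelian, so it has at most three vertices.

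It follows that $C_W(s)\cap C_W(t)$ is finite for distinct $s,t\in\partial$. Otherwise $\langle s,t\rangle$ would be finite, and $st$ would be a non-trivial rotation with infinite centraliser. Apply Lemma \ref{polygon} to a path in $U$ from a neighbour of $s$ to a neighbour of $t$. We obtain $P\in\mathcal P$, and a vertex of the path which meets $P$ and lies in $\ol P$. Moreover $s,t\in P$, because $P$ is almost malnormal. By Lemma \ref{polygon} again, vertices of $U$ cannot meet two distinct members of $\mathcal P$. So $P$ is independent of $s$, $t$ and the path.

If $|\partial|=1$ then $M=\partial$, which is impossible as edges are conjugate into $W$. So by the last two paragraphs $\partial=\{s,t\}$, there is exactly one vertex $v\in U\cap\ol P$, and $\{s,t,v\}$ is a flat triangle. No component of $U\smallsetminus v$ is adjacent to both $s$ and $t$, so any such component would be cut off by the edge $\{s,v\}$ or $\{t,v\}$. Hence $T=\{s,t,v\}$.
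\end{proof}

\begin{defn}
A \emph{matching} between $W$ and $W'$ is a bijection $T\mapsto T'$ between their atoms, together with isomorphisms $f_T\colon W_T\to W'_{T'}$, satisfying the following condition. Two embeddings $\phi\colon F\to W_T$ and $\psi\colon F\to W_U$ of a finite group are conjugate in $W$ if and only if $f_T\phi$ and $f_U\psi$ are conjugate in $W'$.
\end{defn}
\begin{theorem}\label{hyperbolic}
Let $W$ be a hyperbolic Coxeter group and $W'$ any Coxeter group. Then $\wh W\iso\wh{W'}$ if and only if there is a matching between $W$ and $W'$. In particular one-ended hyperbolic Coxeter groups are rigid.
\end{theorem}
\begin{proof}
Let $\wh W=\wh{W'}=G$. By Proposition \ref{discrete} the group of each atom of $W'$ embeds in $W$. So $W'$ contains no $\Z^2$, and is hyperbolic by Moussong's theorem \cite[Chapter 12]{Davis}. Now for each atom $T$ the group $W_T$ is conjugate in $G$ into the group of an atom $T'$ of $W'$, and $W'_{T'}$ is conjugate into the group of an atom $T''$ of $W$. By (C) the composite is a conjugation in $W$. So $T''=T$ and both maps are onto. By symmetry $T\mapsto T'$ is a bijection, and by (C) these conjugations form a matching.

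Conversely suppose that there is a matching. It identifies the conjugacy classes of finite subgroups of $W$ and $W'$, respecting inclusion. We claim that each class occurs equally often as an edge group in the two trees of groups. Let $\mathcal U$ be a set of classes closed under passing to larger finite subgroups. Call two atoms related if their groups contain members of a common class in $\mathcal U$. Considering fixed sets in the Bass--Serre tree, related atoms are joined by a path of edges with groups in $\mathcal U$. Conversely the ends of such an edge are related. So the number of edges with group in $\mathcal U$ is the number of atoms minus the number of classes of the equivalence relation generated, and this is preserved by the matching. Comparing the sets of classes above, and strictly above, a given class proves the claim.

Let $F$ be a finite group. Call a family of $F$-conjugacy classes $[\rho_T]$ of homomorphisms $\rho_T\colon W_T\to F$ coherent if $\rho_T\phi$ is conjugate to $\rho_U\psi$ whenever $\phi,\psi$ as above are conjugate in $W$. Each homomorphism $W\to F$ gives a coherent family. Adding the vertices of the tree one at a time, we see that a coherent family arises from exactly
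\[\prod_T|[\rho_T]|\Big/\prod_E|[\rho_E]|\]
homomorphisms, where $\rho_E$ is the restriction to the edge group $E$. The matching gives a bijection of coherent families, which preserves this number by the claim. So $|{\rm Hom}(W,F)|=|{\rm Hom}(W',F)|$ for all $F$, and the completions are isomorphic.
\end{proof}
\begin{rmk}
Thus the reflection group of any compact hyperbolic Coxeter polytope of dimension at least two is rigid. Together with the virtually abelian case quoted above, the theorem also answers the question in \cite{HMV} of whether virtually surface Coxeter groups are rigid. By Theorem \ref{examples}, one-endedness cannot be dropped from the last assertion.
\end{rmk}

For large type the atoms can be reassembled in essentially one way, as in the abstract theory of M\"uhlherr and Weidmann \cite{MW}.
\begin{theorem}\label{large}
Coxeter groups of large type are rigid.
\end{theorem}
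\begin{proof}
Let $W$ have large type and $\wh W=\wh{W'}=G$. By (D) and Corollary \ref{psub}, a group of rotations of prime order in $W_e$ has normaliser $W_e$ in $G$, and is conjugate into $W_K$ only if $e\subseteq K$. Also each element of order three in $\ol P=\wh P$, for $P\in\mathcal P$, is conjugate into $P$.

Choose $S'$ as small as possible. We first show that $\Gamma'$ has no edge labelled 2. Suppose that $J\subseteq S'$ is a maximal spherical set containing such an edge. By Lemma \ref{super} we may assume $W'_J\leq W_e$. Having a four-subgroup, $W'_J$ contains the central involution $z$ of $W_e$. Then $W_e=C_G(z)=\ol{C_{W'}(z)}$ lies in $W'$, so $W_e=W'_J$. As this dihedral group is reducible, $J=\{x,y,z\}$ with $m_{xy}$ odd. By Lemma \ref{super} any finite subgroup of $W'$ containing $z$ centralises $z$, so $x,y$ are the only neighbours of $z$.

Suppose that the edge $\{x,y\}$ lies on a cycle avoiding $z$. A shortest such cycle $T$ is inseparable. It is not spherical, for then its third vertex would centralise $xy$ and so lie in $W_e$. Nor is it a flat triangle conjugate into some $\ol P$, since $e$ has even label. By Proposition \ref{discrete}, $W'_T$ is conjugate into the group of a non-spherical atom of $W$, which must contain $e$. Hence $e$ lies on a chordless cycle of $\Gamma$. The group of that cycle is a cocompact planar reflection group, so every reflection of $W_e$ has infinite centraliser. One such reflection is $xz$. But $C_{W'}(xz)$ normalises $\langle x,z\rangle$, so it virtually centralises $z$ and is finite. This contradicts Corollary \ref{psub}.

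We may therefore twist so that $x,z$ are the only neighbours of $y$. Replacing $y,z$ by $yz$ then gives a smaller Coxeter generating set, a contradiction. So $W'$ has large type, and the situation is symmetric.

By Lemma \ref{super} there is now a bijection $e\mapsto e'$ between edges with $W_e$ conjugate to $W'_{e'}$. These groups are self-normalising in $G$, so the resulting isomorphism $\theta_e\colon W_e\to W'_{e'}$ is unique up to inner automorphisms. By Proposition \ref{discrete} and the first paragraph, the edges of an inseparable set are carried into a single atom. Ignoring isolated vertices, we obtain by symmetry a bijection $T\mapsto T'$ of atoms, with $e\subseteq T$ if and only if $e'\subseteq T'$.

There are isomorphisms $f_T\colon W_T\to W'_{T'}$ whose restriction to each $W_e$ is conjugate in $W'_{T'}$ to $\theta_e$. If $T$ is a flat triangle then so is $T'$, and we use the graph isomorphism inducing $e\mapsto e'$, since all automorphisms of ${\rm Sym}(3)$ are inner. Otherwise $W_T$ and $W'_{T'}$ are conjugate into each other, and hence conjugate by (C), as in the previous proof. We let $f_T$ be such a conjugation.

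We assemble these maps in two stages. Both use the following standard fact: conjugating an attaching map in a forest of groups, within its target, changes the colimit by an isomorphism which is a conjugation on each vertex group.

A \emph{block} of $\Gamma$ is a maximal 2-connected subgraph, or an edge lying on no cycle. Splitting a block $B$ repeatedly along separating edges shows that the incidence graph of its atoms and edges is a tree, with colimit $W_B$. So the blocks of $\Gamma$ and $\Gamma'$ correspond, and the $f_T$ give isomorphisms $W_B\to W'_{B'}$ sending each involution to a $G$-conjugate of itself.

Finally $W$ is the colimit over the incidence forest of the blocks and the vertices of $\Gamma$. If $\{s,t\}$ is an odd edge of $B$ then $s,t$ are conjugate in $W_B$. So we may reattach $\langle t\rangle$ to $W_B$ along $\langle s\rangle$ and merge these two nodes, again obtaining a forest. After all such merges there is one node of order two for each conjugacy class of reflections. Any other class of involutions meets just one $W_B$, in one conjugacy class, and may be added as a terminal node. Thus $W$ is obtained from the free product of the $W_B$ and one copy of $\Z/2$ for each conjugacy class $c$ of involutions of $G$, by identifying the generator of that copy with an arbitrary element of each non-empty set $c\cap W_B$. The same description holds for $W'$, so $W\iso W'$.
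\end{proof}

Combining Theorems \ref{even}, \ref{examples} and \ref{large}, we obtain the sharp form of the theorem on RACGs, which is the case $L=\{2\}$.
\begin{theorem}\label{labels}
For a set $L$ of integers greater than 1, the following are equivalent.
\begin{enumerate}
\item Coxeter groups with labels in $L$ are distinguished from each other by their profinite completions.
\item Each Coxeter group with labels in $L$ is distinguished from all other Coxeter groups by its profinite completion.
\item $L$ does not contain both 2 and an odd number.
\end{enumerate}
\end{theorem}
\begin{rmk}
For a non-hyperbolic Coxeter group having both the label 2 and odd labels, we have shown that the genus is finite but have not described it.
\end{rmk}

\end{document}
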